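\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,enumerate,booktabs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\disc}{\operatorname{disc}}

\begin{document}

\title[`Standard chains' and normal numbers]{`Standard chains' of determinants and\\ normal numbers of small discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how evenly the fractional parts of $b^n\alpha$ can be distributed, a problem posed by Korobov. In 1999 Levin constructed a number $\alpha$ for which the first $N$ of them have discrepancy $O((\log N)^2/N)$. We show that this order is not optimal: for every base $b\ge2$ there is a computable $\alpha$ with discrepancy $O((\log N)^{23/12}/N)$. Levin's digits come from a tensor power of a unipotent Jordan block, for which a certain periodic array of determinants consists of units. We deform this array over $\Z/b^r\Z$, choosing the ratios of consecutive determinants at random from a set of good lattice multipliers.
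\end{abstract}

\maketitle
\centerline{AMS Subject Classification (2020): 11K16, 11K38, 15A15}

\section{Introduction}

Let $b\ge2$ be an integer. A real number $\alpha$ is normal to base $b$ precisely when the fractional parts $\{b^n\alpha\}$ are uniformly distributed, that is, when the \emph{discrepancy}
\[
 D_N(\alpha,b)=\sup_{0\le\gamma\le1}\left|\frac{|\{\,0\le n<N\mid\{b^n\alpha\}<\gamma\,\}|}{N}-\gamma\right|
\]
tends to zero. The problem of finding the fastest possible rate goes back to Korobov~\cite{Ko} in 1955; see~\cite{Bu} for background. For almost all $\alpha$ the rate is $(\log\log N/N)^{1/2}$, and by Schmidt's theorem~\cite{Sc} it is never $o(\log N/N)$. Levin~\cite{Le} constructed, for each $b$, a number with $D_N=O((\log N)^2/N)$. Becher and Carton~\cite{BeC} found many more numbers satisfying this bound, and to our knowledge it has not been improved. Hofer and Larcher~\cite{HL1,HL2} proved that $(\log N)^2/N$ is the exact order for Levin's number in a prime base, which raises the question of whether any normal number does better. We prove that in every base some number does, by a power of $\log N$.

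Our point of view has a parallel in the work of Glasby, Praeger and Xia~\cite{GPX} on tensor products $J_r\otimes J_s$ of unipotent Jordan blocks in characteristic $p$. They read the Jordan form, and its Norman permutation, from a chain of determinants. The permutation is periodic in $s$, and the `standard' case, in which it is trivial, occurs exactly when no determinant in the chain vanishes modulo $p$ \cite[Propositions 5.1 and 6.1]{GPX}. Levin's construction rests on a similar phenomenon. His matrix is a tensor power of a $2\times2$ unipotent Jordan block, and every cyclic shift of it has unit leading minors. We take such a periodic, standard array of determinants as the basic object, and use the ratios of consecutive determinants, the \emph{pivots}, as coordinates. (Our determinants differ from those of~\cite{GPX}, and no theorem of that paper is needed.) For Hankel matrices a comparable non-vanishing condition is very rigid, being tied to the $t$-adic Littlewood conjecture~\cite{ANL,LS}. Our matrices need not be Hankel, and their pivots are almost free.

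Roughly, the saving arises as follows. Put $m\approx\log N$. Levin's sequence splits into about $m$ subsequences, and each makes a bounded error on each of $m$ scales. We group the digits into letters of length $r$, leaving only $m/r$ scales. The error on one scale is then the discrepancy of a planar lattice whose multiplier is a pivot. For suitably random pivots each such error has bounded \emph{mean}, and the total is $O(m^2/r)$ plus a fluctuation of size $r^{O(1)}m^{3/2}$.

Section~\ref{s:main} states the results, and Section~\ref{s:chain} introduces standard chains. In Section~\ref{s:mult} we find the multipliers, and in Section~\ref{s:random} we build a random chain from them. Finally, Section~\ref{s:proof} turns the chain into a normal number. The idea of concatenating linear images of $0,1,2,\dots$, and of handling the carry by a triangular matrix, is Levin's.

\section{The main results}\label{s:main}

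\begin{theorem}\label{T:main}
For every integer $b\ge2$ there is a computable real number $\alpha$ such that
\[
 D_N(\alpha,b)=O\!\left(\frac{(\log N)^{23/12}}{N}\right)\qquad\text{for }N\ge2.
\]
\end{theorem}

Henceforth $b$ is fixed, and implied constants depend only on $b$. We let $r$ be a sufficiently large power of $2$, and use the parameters of Table~\ref{tab}. Set $R=\Z/B\Z$. An element of $R$ is a \emph{letter}, and is written with $r$ digits in base $b$, the most significant first. Set $\Gamma=b^{-2m}\Z\cap[0,1)$.

\begin{table}[ht]
\caption{The parameters determined by $r$.}\label{tab}
\begin{tabular}{ll}\toprule
$B=b^r$ & the number of letters\\
$M=r^{11}$ & the length of a chain\\
$L=16M$ & the length of a row, a power of $2$\\
$m=Mr=r^{12}$ & so that $B^M=b^m$\\
$T=r^7$ & the threshold for short directions\\ \bottomrule
\end{tabular}
\end{table}

\begin{definition}
Given a finite word $w=d_0d_1d_2\cdots$ of base $b$ digits, let $\xi_i\in\Gamma$ have digits $d_i\cdots d_{i+2m-1}$. Let $\disc(w)$ be the maximum of $\bigl|\,|\{i<N\mid\xi_i<\gamma\}|-N\gamma\,\bigr|$ over $\gamma\in\Gamma$ and $0\le N\le|w|-2m$.
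\end{definition}

Theorem~\ref{T:main} is a quick consequence of the following finite statement.

\begin{theorem}\label{T:word}
There is a word $w$ of length $16mb^m$ with $\disc(w)\ll r^{23}=m^{23/12}$.
\end{theorem}

The arithmetic input to Theorem~\ref{T:word} concerns planar lattices.

\begin{definition}\label{D:test}
Let $G$ and $Q$ be powers of $b$ with $1\le G\le Q\le B$. A \emph{test} consists of a set $P$ of at most $Q/G$ consecutive terms of an integer progression with difference $G$, and a set $I$ of consecutive residues modulo $Q$. Its \emph{error} at a unit $\theta\in R$ is
\[
 X(\theta)=|\{\delta\in P\mid\theta\delta\bmod Q\in I\}|-\frac{|P|\,|I|}{Q}.
\]
\end{definition}

If $G=1$, then the bound on $|P|$ may be ignored, since $Q$ consecutive integers contribute nothing to the error.

\begin{theorem}\label{T:mult}
The group $U=1+bR$ has a subset $U^\circ$ with $|U^\circ|\ge(1-O(r^{-5}))|U|$ such that, for every test and for $\theta$ uniform in $U^\circ$,
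\[
 \max|X(\theta)|\ll r^8,\qquad \Ex|X(\theta)|\ll r^2,\qquad \Ex X(\theta)\ll1.
\]
\end{theorem}

Replacing $I$ by $-I$ shows that the same estimates hold on $-U^\circ$. The third estimate is the essential one. It is easy for the whole of $U$, but there the errors have heavy tails, as in Kesten's theorem~\cite{Ke}. The work lies in removing the tails without moving the mean.

\section{Standard chains and their pivots}\label{s:chain}

A \emph{row} is a function $\Z\to R$ of period $L$. The rows form a module, which we identify with $R^L$. An \emph{arc} is a set of consecutive residues modulo $L$.

\begin{definition}
Given rows $\beta_0,\dots,\beta_{J-1}$ with $J\le M$, set $\Delta_0(K)=1$ and
\[
 \Delta_j(K)=\det\bigl(\beta_k(K+i)\bigr)_{0\le i,k<j}\qquad\text{for $1\le j\le J$ and $K\in\Z$.}
\]
The rows form a \emph{standard chain} if every $\Delta_j(K)$ is a unit. We write $W_j$ for the span of $\beta_0,\dots,\beta_{j-1}$.
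\end{definition}

For a standard chain, an element of $W_J$ may be prescribed freely on any $J$ consecutive positions, and is determined by its values there. Define a linear map $\partial_J\colon R^L\to R^L$ by $(\partial_Jx)(K)=x(K+J)-y(K+J)$, where $y\in W_J$ agrees with $x$ at $K,\dots,K+J-1$. It depends only on $W_J$, and generalises the $J$th difference operator.

\begin{lemma}\label{L:partial}
Let $\beta_0,\dots,\beta_{J-1}$ be a standard chain with $J<M$.
\begin{enumerate}[{\rm (a)}]
\item We have $(\partial_Jx)(K)=x(K+J)+\sum_{i<J}c_{K,i}\,x(K+i)$, where $c_{K,0}$ is a unit if $J\ge1$.
\item For any further row $\beta_J$ we have $(\partial_J\beta_J)(K)=\Delta_{J+1}(K)/\Delta_J(K)$. Thus the longer chain is standard if and only if these \emph{pivots} are units.
\item The kernel of $\partial_J$ is $W_J$. For each arc $S$ of size $L-J$, the map $x\mapsto(\partial_Jx)|_S$ is onto $R^S$.
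\end{enumerate}
\end{lemma}

\begin{proof}
The determinant of $\beta_0,\dots,\beta_{J-1},x$ on the positions $K,\dots,K+J$ equals $\Delta_J(K)(\partial_Jx)(K)$, as we see on subtracting $y$ from $x$. This gives (b), and expanding along $x$ gives (a) with $c_{K,0}=\pm\Delta_J(K+1)/\Delta_J(K)$.

If $S$ starts at $K$, then by (a) we can choose $x(K+J),\dots,x(K+L-1)$ in turn to give $\partial_Jx$ any values on $S$. If $\partial_Jx=0$, then subtract an element of $W_J$ so that $x$ vanishes on $J$ consecutive positions. Now (a) forces $x=0$.
\end{proof}

Let $\pi_k(K)\in\{0,1\}\subset\Z$ be the residue of $\binom Kk$ modulo $2$. For $k<L$ this has period $L$, and the matrix $(\pi_k(K))_{0\le K,k<L}$ is a tensor power of $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. The next lemma is known (see \cite{Le,BC}), and we include a short proof.

\begin{lemma}\label{L:pascal}
For $\pi_0,\dots,\pi_{M-1}$, every determinant $\Delta_j(K)$ equals $\pm1$ in $\Z$.
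\end{lemma}

\begin{proof}
Let $V_j$ be the $\Z$-span of $\pi_0,\dots,\pi_{j-1}$. It suffices to show that elements of $V_j$ take arbitrary integer values on any $j$ consecutive positions. This is clear for $j=1$. By Lucas' theorem, $\pi_{2k}(2K+i)=\pi_k(K)$ and $\pi_{2k+1}(2K+i)=i\,\pi_k(K)$ for $i\in\{0,1\}$. Hence $x\in V_j$ if and only if $u(K)=x(2K)$ and $v(K)=x(2K+1)$ both lie in $V_{\lceil j/2\rceil}$, and $u-v\in V_{\lfloor j/2\rfloor}$. Among $j\ge2$ consecutive positions, $\lceil j/2\rceil$ have one parity and $\lfloor j/2\rfloor$ have the other. By induction we may choose one of $u,v$ to fit the first set, and then $u-v$ to fit the second.
\end{proof}

\section{Good multipliers: proof of Theorem~\ref{T:mult}}\label{s:mult}

In this section $\theta$ is uniform in $U$. Write $e(x)=e^{2\pi ix}$ and $\psi(x)=\{x\}-\frac12$, and let $\|x\|$ be the distance from $x$ to $\Z$. Call a positive integer \emph{smooth} if its prime factors all divide $b$. The sum of $j^{-\sigma}$ over smooth $j$ converges for each $\sigma>0$.

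Fix a test, and put $n=Q/G$, $a=|P|\le n$ and $\omega=(\min P)/Q$, ignoring the trivial case $P=\emptyset$. The indicator function of an arc $[\eta,\eta')$ of $\mathbb{R}/\Z$, less its length, is $\psi(x-\eta')-\psi(x-\eta)$. Hence $X$ is a difference of two sums of the form
\[
 Y(\theta)=\sum_{0\le i<a}\psi\bigl(\theta(\omega+i/n)-\eta\bigr),
\]
and it suffices to prove the three estimates for $Y$.

\subsection{Two bounded sums}

\begin{lemma}\label{L:mean}
We have $\Ex Y\ll1$.
\end{lemma}

\begin{proof}
The $U$-orbit of $z\in B^{-1}\Z/\Z$ is the equally spaced set $z+\langle bz\rangle$. If it has size $q$, then $q\mid B$ and $bqz=0$, so there are at most $b$ orbits of each size. The function $\phi(z)=\Ex\,\psi(\theta z-\eta)$ is constant on orbits, and $|\phi(z)|\le1/q$ because $\sum_{i<q}\psi(x+i/q)=\psi(qx)$.

Each orbit $\mathcal O$ meets $\Omega=\omega+n^{-1}\Z/\Z$ in an equally spaced (or empty) set. It therefore contains $\frac an|\mathcal O\cap\Omega|+O(1)$ of the points $\omega+i/n$ with $0\le i<a$. Thus
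\[
 \Ex Y=\frac an\sum_{z\in\Omega}\phi(z)+O\Bigl(\sum_{q\mid B}\frac bq\Bigr)=\frac an\,\Ex\,\psi\bigl(n(\theta\omega-\eta)\bigr)+O(1)\ll1.\qedhere
\]
\end{proof}

The next bound is of a classical type in the theory of hyperbolic Fourier sums.

\begin{lemma}\label{L:hyp}
Uniformly in real $x,y,Z$, the sum of $e(hx+ky)/(hk)$ over the coprime pairs $(h,k)\in\Z^2$ with $h\equiv k\pmod b$ and $0<|hk|<Z$ is $O(1)$.
\end{lemma}

\begin{proof}
We detect the congruence by additive characters, which only shifts $x$ and $y$. We then remove the coprimality condition by M\"obius inversion, which introduces summable weights $\mu(d)/d^2$. The unrestricted sum equals
\[
 -4\sum_{1\le h<Z}\frac{\sin2\pi hx}{h}\,\sigma(Z/h),\qquad\text{where }\ \sigma(u)=\sum_{1\le k<u}\frac{\sin2\pi ky}{k}.
\]
Recall that partial sums such as $\sigma(u)$ are uniformly bounded. We may assume that $y\notin\Z$. Then $\sigma(u)\ll u\|y\|$, and $\sigma(u)=\sigma(\infty)+O(1/(u\|y\|))$ for $u\|y\|\ge1$. With $H=Z\|y\|$, the sum over $h$ is therefore
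\[
 \sigma(\infty)\sum_{h\le H}\frac{\sin2\pi hx}{h}+O\Bigl(\sum_{h\le H}\frac1H+\sum_{h>H}\frac H{h^2}\Bigr)\ll1.\qedhere
\]
\end{proof}

\subsection{Short directions}

The link between the discrepancy of a lattice and its short dual vectors is classical~\cite{Ni}. We need a version which treats all the moduli $1,b,\dots,B$ together.

\begin{definition}
A \emph{direction} is a coprime pair $\bv=(h,k)$ with $h>0$ and $k\ne0$. Put $g(\bv)=\gcd(k-h\theta,B)$ and, for each power $n'\le B$ of $b$,
\[
 A_{n'}(\bv)=\frac{\gcd(n',g(\bv))^2}{n'h|k|}.
\]
Call $\bv$ \emph{short} if $A_{n'}(\bv)>T$ for some $n'$. Let $N_\theta$ be the number of short directions, and set $U^\circ=\{\theta\in U\mid N_\theta=0\}$. Note that $U^\circ$ does not depend on the test.
\end{definition}

Suppose that $q\mid B$ and $q\mid k-h\theta$. As $\theta$ is a unit and $\gcd(h,k)=1$, we have $\gcd(hk,q)=1$, and $\theta$ is determined modulo $q$. Hence
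\begin{equation}\label{E:prob}
 \Prob(q\mid k-h\theta)\le b/q.
\end{equation}
If $j=n'/\gcd(n',g(\bv))$, then $j$ is smooth, $n'/j$ divides $k-h\theta$, and $A_{n'}(\bv)=n'/(j^2h|k|)$. For $t\ge1$ there are $O(n'r/(tj^2))$ directions with $h|k|<n'/(tj^2)$. So \eqref{E:prob} gives
\begin{equation}\label{E:first}
 \Ex\,|\{\bv\mid A_{n'}(\bv)>t\}|\ll\sum_{j\text{ smooth}}\frac r{tj}\ll\frac rt,
 \qquad\text{and hence}\qquad \Ex N_\theta\ll\frac{r^2}T=r^{-5}.
\end{equation}

We return to the modulus $n$ of our test. Let $\Lambda=\{(h,k)\in\Z^2\mid k\equiv h\theta\bmod n\}$, a lattice of determinant $n$. The multiples of $\bv$ in $\Lambda$ are the multiples of $j_0\bv$, where $j_0=n/\gcd(n,g(\bv))$. Define
\[
 c(h,k)=\frac{n\,e(h\theta\omega-h\eta)\,\bigl(e(ak/n)-1\bigr)}{4\pi^2hk}
 \qquad\text{and}\qquad
 Y_\bv=\sum_{j\ne0,\ j_0\mid j}c(j\bv).
\]
The sum of the absolute values of the terms of $Y_\bv$ is $O(A_n(\bv))$. Let $F_\theta$ be the sum of $A_n(\bv)$ over those $\bv$ which are not short and have $A_n(\bv)>1$.

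\begin{lemma}\label{L:decomp}
For all $\theta\in U$ we have $\ Y-\sum_{\bv\text{ short}}Y_\bv\ll r^2+N_\theta+\min\{F_\theta,rT\}$.
\end{lemma}

\begin{proof}
We use the standard expansion
\[
 \psi(x)=-\sum_{0<|h|<n}\frac{e(hx)}{2\pi ih}+O\Bigl(\min\Bigl\{1,\frac1{n\|x\|}\Bigr\}\Bigr).
\]
The arguments of $\psi$ in $Y$ are distinct elements of one coset of $n^{-1}\Z/\Z$, so the error terms sum to $O(r)$. If $k$ is the least absolute residue of $h\theta$ modulo $n$, then $k\ne0$ and
\[
 \sum_{0\le l<a}e(lk/n)=\frac{n\,(e(ak/n)-1)}{2\pi ik}+O(1).
\]
The other residue $k$ with $|k|<n$ has $c(h,k)\ll1/|h|$. Therefore $Y=\sum c(h,k)+O(r)$, the sum being over $(h,k)\in\Lambda$ with $0<|h|,|k|<n$.

For a short direction $\bv=(h,k)$, the terms of $Y_\bv$ outside this range have $|j|\ge n/\max\{h,|k|\}$, and so contribute $O(1)$. Any other direction that occurs contributes $O(A_n(\bv))$, where $A_n(\bv)=n/|w_1w_2|$ and $(w_1,w_2)=j_0\bv$ is a primitive vector of $\Lambda$ in the range. Sort these vectors into $O(r^2)$ dyadic boxes $H_i\le|w_i|<2H_i$.

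A symmetric rectangle containing two independent vectors of $\Lambda$ contains $O(\text{area}/n)$ vectors of $\Lambda$. So a box with $8H_1H_2\ge n$ holds $O(H_1H_2/n)$ of our vectors, and contributes $O(1)$. For fixed $H_1$, the boxes with $8H_1H_2<n$ hold at most one of our vectors between them, since two would have determinant less than $n$ in absolute value. This leaves $O(r)$ directions, none of them short and each with $1<A_n(\bv)\le T$.
\end{proof}

Next we show that short directions do not attract other large terms. Let $\tau$ be the divisor function. We use Shiu's theorem~\cite{Sh} in the following form. If $\kappa\in\{1,2\}$, $z^{1/10}<z'\le z$, $q<(z')^{9/10}$ and $\gcd(c,q)=1$, then
\begin{equation}\label{E:shiu}
 \sum_{z-z'<y\le z,\ \ y\equiv c\bmod q}\tau(y)^\kappa\ll\frac{z'}{\varphi(q)}\,(\log z)^{2^\kappa-1}.
\end{equation}

\begin{lemma}\label{L:pair}
We have $\Ex(N_\theta F_\theta)\ll1$.
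\end{lemma}

\begin{proof}
We must sum $A_n(\bv)$ over pairs of distinct directions $\bv=(h,k)$ and $\bv'=(h',k')$, where $1<A_n(\bv)\le T$ and $\bv'$ is short. Let $n'$ be least such that $A_{n'}(\bv')>T$. Since $A_1\le1$ and $A_{n'}\le bA_{n'/b}$, we have $A_{n'}(\bv')\le bT$. Put
\[
 q=\gcd(n,g(\bv)),\quad j=n/q,\qquad q'=\gcd(n',g(\bv')),\quad j'=n'/q'.
\]
Let $H_1,H_2,H_1',H_2'$ be the largest powers of $2$ not exceeding $h,|k|,h',|k'|$ respectively, and write $V=H_1H_2$ and $V'=H_1'H_2'$. Then
\begin{equation}\label{E:sizes}
 A_n(\bv)\le\frac q{jV},\qquad 1<\frac q{jV}\le4T,\qquad q'\asymp Tj'V'.
\end{equation}
So for given smooth $j,j'$ there are $O(r\log r)$ choices of $(H_1,H_2)$, and $O(r^2)$ choices of $(H_1',H_2',n')$. Fix all these parameters, and set $q_0=\gcd(q,q')$.

The congruences $k\equiv h\theta\bmod q$ and $k'\equiv h'\theta\bmod q'$ determine $\theta$ modulo $qq'/q_0$, so they hold together with probability at most $bq_0/(qq')$. They also force
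\begin{equation}\label{E:det}
 0\ne hk'-h'k\equiv0\pmod{q_0}\qquad\text{and}\qquad\gcd(hkh'k',q_0)=1.
\end{equation}
We claim that the number of quadruples of the given sizes satisfying \eqref{E:det} is
\begin{equation}\label{E:count}
 O\bigl(r^3(jj')^{1/2}\,VV'/q_0\bigr).
\end{equation}
Granting this, \eqref{E:sizes} shows that our choice of parameters contributes
\[
 \ll\frac q{jV}\cdot\frac{q_0}{qq'}\cdot\frac{r^3(jj')^{1/2}VV'}{q_0}\ll\frac{r^3}{T(jj')^{1/2}}.
\]
Summing over the parameters gives $O(r^6\log r/T)=O(1)$, as required.

To prove \eqref{E:count}, let $Z_1\le Z_2$ be the numbers $H_1H_2'$ and $H_1'H_2$ in increasing order, and let $x,y$ be the corresponding members of $|hk'|,|h'k|$. Then $Z_1\le x<4Z_1$ and $Z_2\le y<4Z_2$. Moreover $y=\pm x+lq_0$ with $0<|l|\le8Z_2/q_0$. There are thus $O(Z_1Z_2/q_0)=O(VV'/q_0)$ pairs $(x,y)$, and each arises from $O(\tau(x)\tau(y))$ quadruples. Set $Z=\max\{V,V'\}$, so that $Z_2\le Z^2$.

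If $Z\le(Tjj')^2$, then $\tau(x)\tau(y)\ll Z^{1/8}\le r^3(jj')^{1/2}$, and \eqref{E:count} follows. The claim is also clear if $Z_2$ is bounded. Otherwise, as $q_0\ll Tjj'\min\{V,V'\}$ by \eqref{E:sizes}, we have
\[
 Z_1\cdot\frac{Z_2}{q_0}\gg\frac Z{Tjj'}\ge Z^{1/2}\ge Z_2^{1/4}.
\]
There are two cases. Note that $\log Z_2\ll r$, and that $\varphi(q_0)\gg q_0$ since $q_0$ is smooth.

\textsc{Case} (i) $Z_1\gg Z_2^{1/8}$. Fix $l$ and the sign. Then $x$ and $y$ each range over an interval of length at most $3Z_1$. The Cauchy--Schwarz inequality and \eqref{E:shiu}, with $\kappa=2$ and $q=1$, give $\sum\tau(x)\tau(y)\ll r^3Z_1$. Now sum over $l$.

\textsc{Case} (ii) $Z_2/q_0\gg Z_2^{1/8}$. Fix $x$. Then $y$ lies in one of two reduced classes modulo $q_0$, so $\sum\tau(y)\ll rZ_2/q_0$ by \eqref{E:shiu}. Now use $\sum\tau(x)\ll rZ_1$.
\end{proof}

The short directions themselves cancel in the mean.

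\begin{lemma}\label{L:short}
We have $\Ex\sum_{\bv\text{ short}}Y_\bv\ll1$.
\end{lemma}

\begin{proof}
We split the sum according to the value $g$ of $g(\bv)$, a divisor of $B$. Given $g$, the direction $\bv=(h,k)$ is short exactly when $h|k|<Z_g$, for some number $Z_g\le g$ independent of $\bv$. Write $n/g=j_0/j_1$ in lowest terms, so that $n/(gj_0^2)=1/(j_0j_1)$. Distinct $g$ give distinct pairs $(j_0,j_1)$ of smooth numbers. It therefore suffices to show that $g$ contributes $O(\log^2(2j_0j_1)/(j_0j_1))$.

Suppose first that $b\nmid g$, and write $n=b^i$. If $i\ge1$, then some prime divisor of $b$ divides $j_0$ at least $i$ times. Thus $j_0\ge2^i$ in all cases, and $\log2g\le\log2nj_1\ll\log2j_0j_1$. By \eqref{E:prob} the contribution is
\[
 \ll\sum_{h|k|<g}\frac1g\cdot\frac n{j_0^2h|k|}\ll\frac{\log^2(2j_0j_1)}{j_0j_1}.
\]

Now suppose that $b\mid g$. Only directions with $h\equiv k\pmod b$ occur. For each of these $h$ is a unit, so $u=h\theta-k$ is uniform in $bR$, and $g(\bv)=\gcd(u,B)$. The number
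\[
 \kappa_j=\Ex\bigl(e(ju\omega)\,\mathbf 1_{\gcd(u,B)=g}\bigr)
\]
is thus independent of $\bv$, and it satisfies $\kappa_{-j}=\kappa_j$ and $|\kappa_j|\le b/g$. Let $S(x,y)$ denote the sum in Lemma~\ref{L:hyp} with $Z=Z_g$. Substituting $h\theta=k+u$ in $c(j\bv)$, and pairing $j$ with $-j$, we find that the contribution is
\[
 \sum_{j>0,\ j_0\mid j}\frac{n\kappa_j}{4\pi^2j^2}\Bigl(S(-j\eta,\,j\omega+aj/n)-S(-j\eta,\,j\omega)\Bigr)\ll\frac n{gj_0^2}=\frac1{j_0j_1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:mult}]
The size of $U^\circ$ is given by \eqref{E:first}. On $U^\circ$, Lemma~\ref{L:decomp} gives $Y\ll r^2+\min\{F_\theta,rT\}$. Since $rT=r^8$, and $\Ex F_\theta\ll r\log T$ by \eqref{E:first}, the first two estimates follow. By Lemmas~\ref{L:decomp}--\ref{L:short} and \eqref{E:first},
\[
 \Ex\bigl(Y\mathbf 1_{N_\theta>0}\bigr)\ll1+r^2\,\Ex N_\theta+\Ex(N_\theta F_\theta)\ll1.
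\]
Subtracting this from the mean in Lemma~\ref{L:mean} gives the third estimate.
\end{proof}

\section{Random standard chains}\label{s:random}

\subsection{Choosing the pivots}

We construct $\beta_0,\dots,\beta_{M-1}$ recursively. Suppose that $J<M$, that $\beta_0,\dots,\beta_{J-1}$ is a standard chain, and that $W_J$ agrees modulo $b$ with the span of $\pi_0,\dots,\pi_{J-1}$. Lemmas~\ref{L:partial}(b) and~\ref{L:pascal} give signs $\varepsilon(K)=\pm1$ with $(\partial_J\pi_J)(K)\equiv\varepsilon(K)\pmod b$. Set
\[
 \mathcal C=\partial_J\bigl((bR)^L\bigr)\qquad\text{and}\qquad\mathcal A=\partial_J\pi_J+\mathcal C.
\]
Let $\nu$ be the law of a row $\Theta$ whose $L$ entries are independent, with $\Theta(K)$ uniform in $\varepsilon(K)U^\circ$. We would like to draw the pivots from $\nu$. However, since $\beta_J$ must be periodic, we can only use rows in $\mathcal A$. This restriction turns out to be harmless.

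\begin{lemma}\label{L:close}
We have $\nu(\mathcal A)>0$. If $S$ is an arc of size at most $L-4M$, then the law of $\Theta|_S$ conditioned on $\Theta\in\mathcal A$ has density at most $3$ with respect to its law under $\nu$.
\end{lemma}

\begin{proof}
Let $\epsilon=1-|U^\circ|/|U|\ll r^{-5}$. For a character $\chi$ of the additive group $bR$, let $f_K(\chi)$ be the absolute value of the mean of $\chi(\Theta(K)-(\partial_J\pi_J)(K))$. Then $f_K(\chi)\le2\epsilon$ for $\chi\ne1$, and $\sum_{\chi\ne1}f_K(\chi)^2\le2\epsilon$ by Parseval's identity. Hence $\sum_\chi f_K(\chi)^4\le1+8\epsilon^3$.

Let $\mathcal C^\perp$ be the group of characters $\chi=(\chi_K)$ of $(bR)^L$ which are trivial on $\mathcal C$. Choose disjoint arcs $I_1,\dots,I_4$ of size $M$ outside $S$. By Lemma~\ref{L:partial}(c), $\mathcal C$ projects onto the coordinates outside $I_i$. So an element of $\mathcal C^\perp$ is determined by its components in $I_i$. We expand the indicator function of $\mathcal A$ in characters and apply H\"older's inequality. For any value of $\Theta|_S$ this gives
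\begin{align*}
 \Bigl|\,|\mathcal C^\perp|\cdot\nu(\mathcal A\mid\Theta|_S)-1\Bigr|
 &\le\sum_{1\ne\chi\in\mathcal C^\perp}\ \prod_{i=1}^4\prod_{K\in I_i}f_K(\chi_K)\\
 &\le\prod_{i=1}^4\Bigl(\sum_{1\ne\chi\in\mathcal C^\perp}\ \prod_{K\in I_i}f_K(\chi_K)^4\Bigr)^{1/4}
 \le(1+8\epsilon^3)^M-1.
\end{align*}
As $M\epsilon^3\ll r^{-4}$, the last quantity is at most $1/2$. Both assertions follow.
\end{proof}

Draw $\Theta_J$ from $\nu$ conditioned on $\mathcal A$. By Lemma~\ref{L:partial}(c) there is a unique row $\beta_J$ such that
\begin{equation}\label{E:stair}
 \partial_J\beta_J=\Theta_J\qquad\text{and}\qquad\beta_J(-1)=\dots=\beta_J(-J)=0.
\end{equation}
The longer chain is standard, and $\beta_J\in\pi_J+(bR)^L+W_J$, so the recursion continues. Every pivot of the resulting chain lies in $\pm U^\circ$.

\subsection{The error on one scale}

An \emph{offset} is a pair $(K,\rho)$ with $0\le K<L$ and $0\le\rho<r$. For a row $x$, write out the digits of $x(K),x(K+1),\dots$, delete the first $\rho$ of them, and let $\xi_{K,\rho}(x)\in\Gamma$ be formed from the next $2m$. Given a row $s$, an integer $0\le a<B$ and $\gamma\in\Gamma$, define
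\[
 E_{J,K,\rho}(s,a,\gamma)=\sum_{\delta=1}^a\Bigl(|\{x\in s-\delta\beta_J+W_J\mid\xi_{K,\rho}(x)<\gamma\}|-B^J\gamma\Bigr).
\]

\begin{lemma}\label{L:scale}
We have $E_{J,K,\rho}(s,a,\gamma)=X(\Theta_J(K))+X'(\Theta_J(K+1))+O(1)$. Here $X$ is the error of a test determined by $s,a,\gamma,W_J$ and the offset, and $X'$ is the error of a test determined by these and $\Theta_J(K)$. In particular, $E_{J,K,\rho}(s,a,\gamma)\ll r^8$.
\end{lemma}

\begin{proof}
Put $G=b^{r-\rho}$. On the coset $s-\delta\beta_J+W_J$ we have
\begin{equation}\label{E:coset}
 \partial_Jx=\partial_Js-\delta\Theta_J.
\end{equation}
We claim that each string of $Jr$ digits begins $\xi_{K,\rho}(x)$ for exactly one $x$ in the coset. This is trivial for $J=0$. For $J\ge1$ the string specifies $x(K)\bmod G$, the letters $x(K+1),\dots,x(K+J-1)$, and the top $\rho$ digits of $x(K+J)$. The first two conditions leave $b^\rho$ rows of the coset. By \eqref{E:coset} and Lemma~\ref{L:partial}(a), their letters $x(K+J)$ fill a residue class modulo $G$. Exactly one of these has the required top digits, and the claim follows.

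Let $x_\delta$ be the row whose string agrees with that of $\gamma$. The $\delta$th term of $E_{J,K,\rho}$ is then
\[
 \mathbf 1\bigl[\{B^J\xi_{K,\rho}(x_\delta)\}<\{B^J\gamma\}\bigr]-\{B^J\gamma\}.
\]
The digits of $\{B^J\xi_{K,\rho}(x_\delta)\}$ begin with those of $v_\delta=x_\delta(K+J)\bmod G$, followed by those of $v'_\delta=x_\delta(K+J+1)$. Correspondingly, write $\{B^J\gamma\}=(y+(y'+\vartheta)/B)/G$ with integers $0\le y<G$ and $0\le y'<B$, and with $0\le\vartheta<1$.

By \eqref{E:coset} at $K$ we have $v_\delta\equiv z-\delta\Theta_J(K)\pmod G$, where $z$ depends only on $s,\gamma,W_J$ and the offset. Hence the set $P'$ of $\delta\in[1,a]$ with $v_\delta=y$ is a progression with difference $G$, of size $a/G+O(1)$ and at most $B/G$. For $\delta\in P'$, the letters $x_\delta(K+1),\dots,x_\delta(K+J)$ are all dictated by $\gamma$. So \eqref{E:coset} at $K+1$ gives $v'_\delta=z'-\delta\Theta_J(K+1)$, where $z'$ depends only on the same data as $z$. At most one $\delta\in P'$ has $v'_\delta=y'$. Therefore $E_{J,K,\rho}(s,a,\gamma)$ equals
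\[
 \Bigl(|\{\delta\in[1,a]\mid v_\delta<y\}|-\frac{ay}G\Bigr)+\Bigl(|\{\delta\in P'\mid v'_\delta<y'\}|-\frac{|P'|y'}B\Bigr)+O(1).
\]
The first bracket is the error of a test with difference $1$ and modulus $G$, and the second is that of a test with difference $G$ and modulus $B$. The last assertion follows from Theorem~\ref{T:mult}.
\end{proof}

\begin{proposition}\label{P:conc}
There is a constant $C$ with the following property. Fix a row $s$ and integers $a_0,\dots,a_{M-1}\in[0,B)$, and let each $\gamma_{J,K,\rho}\in\Gamma$ be a function of $\beta_0,\dots,\beta_{J-1}$. Then
\[
 \Prob\Bigl(\,\Bigl|\sum_{J<M}\sum_{K,\rho}E_{J,K,\rho}(s,a_J,\gamma_{J,K,\rho})\Bigr|>Cr^{23}\Bigr)\le b^{-20m}.
\]
\end{proposition}

\begin{proof}
Split the positions $K$ into two arcs of size $L/2$. Fix one of them, and let $Z_J$ be the sum of the terms with index $J$ and with $K$ in this arc. Let $S$ be the arc with its next position adjoined. Condition on $\beta_0,\dots,\beta_{J-1}$. By Lemma~\ref{L:scale},
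\[
 Z_J=\sum_{K\in S}\Phi_K+O(Lr),
\]
where $\Phi_K$ is a sum of at most $2r$ errors of tests at $\Theta_J(K)$, and these tests depend only on the earlier entries of $\Theta_J|_S$.

Suppose for the moment that $\Theta_J|_S$ has the product law given by $\nu$. Conditionally on the earlier entries, Theorem~\ref{T:mult} gives $\Phi_K\ll r^9$, $\Ex|\Phi_K|\ll r^3$ and $\Ex\Phi_K\ll r$, whence $\Ex\Phi_K^2\ll r^{12}$. For $\lambda=\pm r^{-11}$ we have $|\lambda\Phi_K|\le1$, so
\[
 \Ex\,e^{\lambda\Phi_K}\le1+\lambda\,\Ex\Phi_K+\lambda^2\,\Ex\Phi_K^2\le1+O(r^{-10}).
\]
As $L=16r^{11}$, the mean of $\exp(\lambda\sum_{K\in S}\Phi_K)$ is at most $e^{O(r)}$.

By Lemma~\ref{L:close}, passing to the true law of $\Theta_J$ costs a factor of at most $3$. Also $\lambda Lr=O(r)$. Thus $\Ex(e^{\lambda Z_J}\mid\beta_0,\dots,\beta_{J-1})\le e^{O(r)}$, and so $\Ex\exp(\lambda\sum_JZ_J)\le e^{O(Mr)}=e^{O(m)}$. Since $|\lambda|r^{23}=m$, the result follows from Markov's inequality, applied to both signs of $\lambda$ and both arcs.
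\end{proof}

\section{From chains to normal numbers: proofs of Theorems~\ref{T:word} and~\ref{T:main}}\label{s:proof}

For $0\le t<B^M$ with base $B$ expansion $t=\sum_Jt_JB^J$, set $x_t=\sum_Jt_J\beta_J$. Let $w$ consist of the digits of $x_t(0),\dots,x_t(L-1)$ for $t=0,1,\dots,B^M-1$ in turn. Its length is $LrB^M=16mb^m$.

\begin{lemma}\label{L:tail}
Let $1\le\ell\le M$, $0\le\rho<r$ and $d=\ell r-\rho$. The last $d$ digits of the word $x_t(0)\cdots x_t(L-1)$ correspond bijectively to $t\bmod b^d$, and the bijection depends only on $\beta_0,\dots,\beta_{\ell-1}$.
\end{lemma}

\begin{proof}
By \eqref{E:stair}, $x_t(L-1-i)=\sum_{J\le i}t_J\beta_J(-1-i)$ for $i<M$. The coefficient $\beta_i(-1-i)$ is a unit, because $\Delta_{i+1}(-1-i)$ is a unit and its matrix is triangular. So the last $\ell-1$ letters correspond to $t_0,\dots,t_{\ell-2}$. Given these, $x_t(L-\ell)\bmod b^{r-\rho}$ corresponds to $t_{\ell-1}\bmod b^{r-\rho}$.
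\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:word}]
A row has $Lr=16m$ digits. So, at a cost of $O(m)$, we need only consider initial segments of $w$ consisting of $t^*$ complete rows, where $t^*=\sum_Ja_JB^J<B^M$. Put $s=x_{t^*}$. The rows $x_t$ with $t<t^*$ are exactly the members of the cosets $s-\delta\beta_J+W_J$ with $J<M$ and $1\le\delta\le a_J$. Hence, for each offset and each $\gamma\in\Gamma$,
\begin{equation}\label{E:cyclic}
 |\{t<t^*\mid\xi_{K,\rho}(x_t)<\gamma\}|-t^*\gamma=\sum_{J<M}E_J(\gamma),
\end{equation}
where $E_J(\gamma)$ abbreviates $E_{J,K,\rho}(s,a_J,\gamma)$.

Fix an offset, and put $\ell=L-K$ and $d=\ell r-\rho$. Let $\zeta_t\in\Gamma$ be formed from the $2m$ digits of $w$ starting at this offset in row $t$. After $d$ digits, $\zeta_t$ continues into $x_{t+1}$, whereas $\xi_{K,\rho}(x_t)$ wraps round to the start of $x_t$. We must estimate
\[
 \mathcal E_{K,\rho}=|\{t<t^*\mid\zeta_t<\gamma\}|-t^*\gamma.
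\]

\textsc{Case} (i) $\ell>M$. If $d\ge2m$, then $\zeta_t=\xi_{K,\rho}(x_t)$. If $d<2m$, then these two numbers share their first $d$ digits, which determine $t$ by Lemma~\ref{L:tail}. They therefore compare differently with $\gamma$ for at most one $t$. In either event $\mathcal E_{K,\rho}=\sum_JE_J(\gamma)+O(1)$.

\textsc{Case} (ii) $\ell\le M$. Let $\gamma_0$ be $\gamma$ truncated to $d$ digits. Under Lemma~\ref{L:tail} these digits correspond to a class $u\bmod b^d$. Let $\gamma_1$ be the $d$-digit fraction corresponding to $u+1$, and set $\gamma_2=\gamma_1+\gamma-\gamma_0\in\Gamma$. Then $\gamma_1$ and $\gamma_2$ are functions of $\gamma$ and $\beta_0,\dots,\beta_{\ell-1}$. Moreover, $\zeta_t<\gamma$ if and only if one of the mutually exclusive conditions
\[
 \xi_{K,\rho}(x_t)<\gamma_0,\qquad\qquad\gamma_1\le\xi_{K,\rho}(x_{t+1})<\gamma_2
\]
holds. Replacing $t+1$ by $t$ changes the second count by at most $1$. So by \eqref{E:cyclic},
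\[
 \mathcal E_{K,\rho}=\sum_{J<M}E_J(\gamma_0)+\sum_{J<M}\bigl(E_J(\gamma_2)-E_J(\gamma_1)\bigr)+O(1).
\]
In the second sum, the terms with $J\le\ell-2$ together concern fewer than $B^{\ell-1}\le b^d$ consecutive values of $t$. At most one of these is congruent to $u+1$ modulo $b^d$, and $\gamma_2-\gamma_1<b^{-d}$, so these terms total $O(1)$. The term $J=\ell-1$ is $O(r^8)$ by Lemma~\ref{L:scale}. For $J\ge\ell$, both $\gamma_1$ and $\gamma_2$ are functions of $\beta_0,\dots,\beta_{J-1}$, once $\gamma$ is fixed.

Now sum over the $Lr$ offsets, noting that $E_J(0)=0$. Up to an error $O(Lr\cdot r^8)=O(r^{20})$, we see that $\sum_{K,\rho}\mathcal E_{K,\rho}$ is a signed sum of three sums of the type in Proposition~\ref{P:conc}, whose functions $\gamma_{J,K,\rho}$ are specified by $\gamma$.

The actual row $s$ depends on the chain, so we take a union over all rows. The number of triples $(s,t^*,\gamma)$ with $s\in R^L$ arbitrary is $B^L\cdot B^M\cdot b^{2m}=b^{19m}$. Since $3b^{19m}b^{-20m}<1$, there is a chain for which all of these sums are at most $Cr^{23}$ in absolute value. For this chain, $\disc(w)\ll r^{23}$.
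\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Fix a large $i_0$. For $i\ge i_0$ take $r=2^i$ and $m_i=r^{12}$, and let $w_i$ be the lexicographically first word of length $16m_ib^{m_i}$ which minimises $\disc$. The number $\alpha$ with base $b$ expansion $0.w_{i_0}w_{i_0+1}\cdots$ is computable, and $\disc(w_i)\ll m_i^{23/12}$ by Theorem~\ref{T:word}.

Consider the indices $n$ belonging to an initial segment of one word $w_i$. Discarding the last $2m_i$ of them costs $O(m_i)$. Rounding $\gamma\in[0,1]$ up or down to a multiple of $b^{-2m_i}$ costs at most $|w_i|b^{-2m_i}\le1$. For such a multiple, the condition $\{b^n\alpha\}<\gamma$ depends only on $2m_i$ digits. So these indices contribute $O(m_i^{23/12})$ to $ND_N(\alpha,b)$.

Suppose that the $N$th digit of $\alpha$ lies in $w_i$ with $i>i_0$. Then $N\ge b^{m_{i-1}}$, so $m_i=2^{12}m_{i-1}\ll\log N$. As the $m_j$ grow geometrically,
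\[
 ND_N(\alpha,b)\ll\sum_{j\le i}m_j^{23/12}\ll m_i^{23/12}\ll(\log N)^{23/12}.
\]
The finitely many smaller $N$ affect only the implied constant.
\end{proof}

\begin{remark}
Theorem~\ref{T:main} answers the question of whether Levin's order can be beaten, but it does not determine the exact order in Korobov's problem. That order lies between $\log N/N$ and $(\log N)^{23/12}/N$. We have not optimised the exponent. Our number is computable but, unlike Levin's, it is not given by a formula.
\end{remark}

\end{document}
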